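\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\H{{\mathbb H}}
\def\X{{\mathbb X}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\E{{\mathbb E}}
\def\Q{{\mathcal Q}}
\def\G{{\mathcal G}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\d{{\partial}}
\def\eps{\varepsilon}
\def\si{{\sigma}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem*{nota}{Notation}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Soliton resolution on a product of hyperbolic spaces]{Soliton
resolution for radial nonlinear Schr\"odinger equations on a product of
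hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for radial solutions to nonlinear
Schr\"odinger equations on $\H^3\times\H^3\times\H^3$. For every
nonlinearity which is cubic at the origin and saturates at infinity,
every radial solution of finite energy is asymptotically the sum of a
free wave and of a term converging to the set of standing waves. No
smallness, genericity or spectral assumption is made. The main step
shows that the geometry at infinity forces every solution other than a
standing wave to radiate. It rests on an analysis of the field along an
edge of the Weyl chamber, and on a local version of Titchmarsh's
convolution theorem.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

We consider the large time dynamics of the equation
\begin{equation}\label{eq:nls}
 i\d_t u+\Delta_\X u=f(|u|^2)u\quad;\quad u_{\mid t=0}=u_0,
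\end{equation}
on the symmetric space of rank three
\[
 \X=\H^3\times\H^3\times\H^3 .
\]
A function on $\X$ is called radial if it is invariant under the
rotations of each factor about its origin. It then depends only on the
three distances $x_1,x_2,x_3$ to these origins. We assume
\begin{equation}\label{eq:f}
 f\in C^2([0,\infty[;\R),\quad f(0)=0,\quad f'(0)\ne0,\quad
 \sup_{s\ge0}\big(|f(s)|+s|f'(s)|\big)<\infty .
\end{equation}
There is no sign condition. The model case is the focusing saturable
nonlinearity $f(s)=-s/(1+s)$. Under \eqref{eq:f}, all $H^1$ solutions
are global and bounded in $H^1$. We write $U(t)=e^{it\Delta_\X}$.

Banica, Carles and Staffilani \cite{BCS} showed that on hyperbolic
space every power is short range, and proved asymptotic completeness for
radial defocusing equations on $\H^3$. The symmetry and dimension
restrictions were lifted in \cite{AP,IS}, the energy-critical case was
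treated in \cite{IPS,ZZZ}, and small data scattering on symmetric spaces
of any rank was proved in \cite{AMPVZ}. Focusing equations have standing
waves \cite{CM}, and their dynamics has been described below the ground
state \cite{BD}. For arbitrary data, asymptotic completeness has to take
the form of the \emph{soliton resolution conjecture}
\cite{SofferICM,Tao}: standing waves and free waves should be the only
asymptotic states. We prove that this is the case for radial solutions
to \eqref{eq:nls}.

\smallbreak
A \emph{standing wave} is a solution $e^{i\omega t}Q$, where
$\omega\in\R$ and $Q\in H^1_{\rm rad}(\X)$ solves
\[
 -\Delta_\X Q+\omega Q+f(|Q|^2)Q=0 .
\]
We call $Q$ its profile, and we allow $Q=0$. A solution is
\emph{non-radiating} if $U(-t)u(t)$ tends weakly to zero both as
$t\to+\infty$ and as $t\to-\infty$. The first result classifies such
solutions.

\begin{theo}\label{theo:rigid}
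Assume \eqref{eq:f}. Every non-radiating solution
$u\in C(\R;H^1_{\rm rad}(\X))$ to \eqref{eq:nls} is a standing wave
$e^{i\omega t}Q$, with $\omega\ge-3$.
\end{theo}

A solution whose orbit is relatively compact in $H^1$ is non-radiating.
Thus \eqref{eq:nls} has no radial breather, whether periodic,
quasi-periodic or chaotic, for any $f$ as in \eqref{eq:f}. The second
result describes all radial solutions.

\begin{theo}\label{theo:SR}
Assume \eqref{eq:f}, and let $u_0\in H^1_{\rm rad}(\X)$. There exist
$u_+\in H^1_{\rm rad}(\X)$ and a compact connected set
$\mathcal K\subset H^1_{\rm rad}(\X)$ of profiles of standing waves, all
of mass $\|u_0\|_{L^2}^2-\|u_+\|_{L^2}^2$, such that the solution to
\eqref{eq:nls} satisfies
\[
 \inf_{Q\in\mathcal K}\|u(t)-U(t)u_+-Q\|_{H^1(\X)}\to0
 \quad\text{as }t\to+\infty .
\]
The same holds as $t\to-\infty$.
\end{theo}

If the profiles of that mass are isolated up to phase, connectedness
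gives $u(t)=e^{i\theta(t)}Q+U(t)u_++o(1)$ for a single $Q$. In the model
case, $\mathcal K\ne\{0\}$ for a nonempty open set of data (see
Appendix~\ref{sec:app}). Saturation may be replaced by an \emph{a priori}
bound.

\begin{cor}\label{cor:bounded}
Let $f\in C^2([0,\infty[;\R)$ with $f(0)=0$ and $f'(0)\ne0$, for instance
a cubic or cubic-quintic nonlinearity with any signs. The conclusion of
Theorem~\ref{theo:SR} as $t\to+\infty$ holds for every solution in
$C(\R_+;H^1_{\rm rad}(\X))\cap L^\infty(\R_+\times\X)$.
\end{cor}

To our knowledge, Theorem~\ref{theo:SR} is the first soliton resolution
theorem for data of arbitrary size for a Schr\"odinger equation with a
fixed local nonlinearity, on a homogeneous space, that uses neither
integrability nor self-duality. The proof requires no information on the
standing waves, on their internal modes, or on a Fermi golden rule. On
the other hand, it uses the three factors and the cubic behavior of the
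nonlinearity at the origin. It does not settle the conjecture on a single
hyperbolic space, nor for non-integer powers.

\smallbreak
The mechanism is as follows. A non-radiating solution has a far field
made of evanescent waves, which decay like $e^{-\sqrt\nu\,|x|}$ and
oscillate like $e^{i\nu t}$. Let $\nu_0$ be the lowest frequency present.
If another frequency $\nu_1>\nu_0$ is present, the cubic term creates the
frequency $2\nu_0-\nu_1<\nu_0$, at which the far field must vanish. In
rank one this is one scalar condition for each frequency, and a
contribution from the core of the solution could restore it. On $\X$, the
volume growth concentrates the source along the edges of the Weyl
chamber. An edge contributes a singularity to the far field, which the
core cannot cancel. Since there are two transverse variables, we obtain
enough conditions to conclude that the cubic power of the far field has
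no frequency below $\nu_0$, at leading order. A convolution theorem then
excludes $\nu_1$, even when the time spectrum is continuous.

\begin{nota}
We write $A\lesssim B$ if $A\le CB$, where $C$ may depend on $f$ and on
the solutions considered, but not on time or position. The space of
compactly supported distributions is $\mathcal E'$. Points of $\R^3$ are
written $x=(x',y)$, with $x'=(x_1,x_2)$. The dot product is extended
bilinearly to complex vectors.
\end{nota}

Section~\ref{sec:review} reviews earlier work and the classical facts
that we use. In Section~\ref{sec:flat} we reduce \eqref{eq:nls} to an
equation on $\R^3$, and in Section~\ref{sec:compact} we prove asymptotic
compactness. The far field is constructed in Section~\ref{sec:far}, and
the edge is analyzed in Section~\ref{sec:edge}. The convolution theorem
is proved in Section~\ref{sec:titch}. The main results are inferred in
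Section~\ref{sec:proof}. Appendix~\ref{sec:app} discusses when standing
waves do occur.

\section{A review of soliton resolution}
\label{sec:review}

\subsection{Known cases and weak forms}
Resolution into solitons is known for the integrable cubic equation on
the line \cite{BJM}, for the equivariant self-dual
Chern--Simons--Schr\"odinger equation \cite{KKO}, for the
Calogero--Moser derivative equation \cite{KK}, and for the radial
energy-critical wave equation \cite{DKM,JL}. In each case the solitons
are explicit.

For general nonlinearities on $\R^d$, $d\ge5$, Tao \cite{Tao} proved that
bounded radial solutions split into a free wave and a term approaching a
compact invariant set. Identifying that set with the standing waves was
left open. We use his double Duhamel argument in
Section~\ref{sec:compact}. See \cite{HJW} for recent progress on weak
forms of the conjecture in $\R^3$. Soffer
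\cite[Theorem~3]{Soffer} constructed radial solutions on $\R^2$ which are
not the sum of a free wave and a localized term, for nonlinearities some
of which satisfy \eqref{eq:f}. The analogue of Theorem~\ref{theo:SR} on
$\R^2$ is therefore false.

\subsection{The spectral approach}
The idea of reducing the time spectrum of a limit solution to a point by
Titchmarsh's theorem is due to Komech and Komech \cite{KomKom}, for a
Klein--Gordon field coupled to an oscillator. Their argument does not
apply to Schr\"odinger equations, where the spectrum is only confined to
a half-line \cite[Remark~3.12]{Komech}. For a class of algebraic
nonlinearities, Comech \cite{Comech} proved that solutions are standing
waves if their time spectrum is \emph{assumed} compact.
Proposition~\ref{prop:titch} below needs no such assumption.

Section~\ref{sec:edge} is inspired by the principle that corners always
scatter \cite{BPS}; here the role of corners is played by complex poles
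of the inverse volume density. Section~\ref{sec:titch} uses Gaussian
localization as in analytic microlocal analysis \cite{Sjostrand}, and a
choice of maximum point in the spirit of Wiman--Valiron theory.

\subsection{Three facts on supports}
Let $m,m'\in\mathcal E'(\R^d)$.
\begin{itemize}
\item[(PW)] For some $N$ and all $P\in\C^d$,
\[
 |\langle m,e^{-p\cdot P}\rangle|\lesssim(1+|P|)^N
 \exp\Big(\sup_{p\in\supp m}(-p\cdot\RE P)\Big).
\]
The bound is uniform for $m$ in a bounded set of distributions supported
in a fixed compact set, if the supremum is taken over that set
\cite[Theorem~7.3.1]{Hor}.
\item[(L)] If $d=1$ and $\langle m,e^{-\tau p}\rangle=O(e^{-a\tau})$ as
$\tau\to+\infty$, then $\supp m\subset[a,\infty[$. This follows from the
Phragm\'en--Lindel\"of principle and \cite[Theorem~7.3.1]{Hor}.
\item[(TL)] The convex hull of $\supp(m*m')$ is the sum of the convex
hulls of $\supp m$ and $\supp m'$ \cite[Theorem~4.3.3]{Hor}.
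\end{itemize}

\section{Reduction to $\R^3$ and consequences}
\label{sec:flat}

Let $S(x)=\sinh x_1\sinh x_2\sinh x_3$. For radial $u$ we have
$S\Delta_\X u=(\Delta-3)(Su)$, where $\Delta$ is the Laplacian of $\R^3$.
Multiplication by $S$ identifies $H^1_{\rm rad}(\X)$ with
$H^1_{\rm odd}$, the space of functions in $H^1(\R^3)$ which are odd in
each variable. With $v=e^{3it}Su$, equation \eqref{eq:nls} becomes
\begin{equation}\label{eq:flat}
 i\d_tv+\Delta v=F(v):=f\big(|v|^2/S^2\big)v .
\end{equation}
By \eqref{eq:f}, the map $\mathcal N(z)=f(|z|^2)z$ satisfies
\begin{equation}\label{eq:DN}
 |D\mathcal N(z)|\lesssim\min(1,|z|^2),\qquad
 \big|D\mathcal N(z)-f'(0)D(|z|^2z)\big|\lesssim|z|^{2+1/10}.
\end{equation}
In particular it is globally Lipschitz. The standard theory \cite{Caz}
gives a unique global solution in $L^2$, persistence of $H^1$ regularity,
and conservation of mass and energy. The potential energy is bounded by a
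multiple of the mass, so $v\in L^\infty(\R;H^1_{\rm odd})$.

\begin{lem}\label{lem:V}
Let $v,v'$ lie in a bounded subset of $H^1_{\rm odd}$. Set
$V=\min(1,|v|^2/S^2)$, and define $V'$ likewise. Then
\begin{equation}\label{eq:V}
 \|e^{|x|/15}V\|_{L^r(\R^3)}\lesssim1,\qquad 1\le r\le5,
\end{equation}
\begin{equation}\label{eq:F}
\begin{gathered}
 |F(v)|\lesssim V|v|,\qquad
 |\d_jF(v)|\lesssim V\big(|\d_jv|+|v|+|v/x_j|\big),\\
 |F(v')-F(v)|\lesssim(V+V')|v'-v| .
\end{gathered}
\end{equation}
Moreover,
\begin{equation}\label{eq:disp}
 \big|\langle e^{it\Delta}F(v'),F(v)\rangle_{H^1}\big|
 \lesssim(1+|t|)^{-5/2}.
\end{equation}
\end{lem}

\begin{proof}
Since $V^r\le V\le|v/S|^{1/2}$, H\"older's inequality gives
\[
 \int e^{|x|/3}V^r\le\|v\|_{L^2}^{1/2}
 \big\|e^{|x|/3}|S|^{-1/2}\big\|_{L^{4/3}}\lesssim1,
\]
which implies \eqref{eq:V}. The bounds \eqref{eq:F} follow from
\eqref{eq:DN} and from
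\[
 \d_jF(v)=D\mathcal N(v/S)\d_jv+
 \coth x_j\,\big(F(v)-D\mathcal N(v/S)v\big).
\]
By Hardy's inequality, $F(v)$ and $\d_jF(v)$ are then bounded in $L^2$
and in $L^1((1+|x|)dx)$. Each of them is odd in some variable $x_k$. In
the kernel of $e^{it\Delta}$, we may thus replace
$e^{-ix_k\tilde x_k/2t}$ by $-i\sin(x_k\tilde x_k/2t)$. This gains a
factor $|t|^{-1}$ over the usual rate $|t|^{-3/2}$, and proves
\eqref{eq:disp}.
\end{proof}

\section{Asymptotic compactness in $H^1_{\rm rad}(\X)$}
\label{sec:compact}

A solution to \eqref{eq:flat} is non-radiating if and only if
\begin{equation}\label{eq:nonrad}
 v(t)=-i\int_{-\infty}^te^{i(t-s)\Delta}F(v(s))\,ds
 =i\int_t^{+\infty}e^{i(t-s)\Delta}F(v(s))\,ds,
\end{equation}
the integrals converging weakly in $H^1$.

\begin{prop}\label{prop:compact}
Let $v$ solve \eqref{eq:flat}, with $v(0)=v_0\in H^1_{\rm odd}$. Then
$e^{-it\Delta}v(t)$ has a weak limit $v_+$ as $t\to+\infty$. Set
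$r(t)=v(t)-e^{it\Delta}v_+$. Every sequence $t_n\to+\infty$ has a
subsequence along which $r(t_n)\to\tilde v(0)$ in $H^1$, where $\tilde v$
is a non-radiating solution.
\end{prop}

\begin{proof}
For $\phi$ in the Schwartz class,
$|\langle F(v(s)),e^{is\Delta}\phi\rangle|\lesssim(1+|s|)^{-3/2}$. Hence
$v_+$ exists, and
\begin{equation}\label{eq:r}
 r(t)=i\int_t^{+\infty}e^{i(t-s)\Delta}F(v)\,ds
 =e^{it\Delta}(v_0-v_+)-i\int_0^te^{i(t-s)\Delta}F(v)\,ds .
\end{equation}
The functions $v_n=v(t_n+\cdot)$ are bounded in
$L^\infty H^1\cap W^{1,\infty}H^{-1}$. Along a subsequence, for every
$t$, $v_n(t)\to\tilde v(t)$ weakly in $H^1$ and strongly in
$L^2_{\rm loc}$. Then $F(v_n(t))\rightharpoonup F(\tilde v(t))$ in $H^1$.
Write \eqref{eq:r} at time $t_n+t$, and test it against $\phi$. Free waves
tend weakly to zero, so dominated convergence shows that $\tilde v$
satisfies \eqref{eq:nonrad}, and that
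$r(t_n)\rightharpoonup\tilde v(0)$.

It remains to prove convergence of the norms. Pairing the two
expressions in \eqref{eq:r}, and using
$e^{-it\Delta}r(t)\rightharpoonup0$, we find
\[
 \|r(t_n)\|_{H^1}^2=o(1)-\int_{-t_n}^0\int_0^{+\infty}
 \big\langle e^{i(s-s')\Delta}F(v_n(s')),F(v_n(s))\big\rangle_{H^1}
 ds'\,ds .
\]
By \eqref{eq:nonrad}, the same formula gives $\|\tilde v(0)\|_{H^1}^2$,
with $\tilde v$ and $-\infty$ in place of $v_n$ and $-t_n$. For
$s\ne s'$, the kernel of $e^{i(s-s')\Delta}$ is smooth and bounded. The
functions $F(v_n)$ and $\nabla F(v_n)$ converge weakly in $L^2$ and are
bounded in $L^1((1+|x|)dx)$. So the integrand converges pointwise. By
\eqref{eq:disp}, it is dominated by $C(1+|s-s'|)^{-5/2}$, which is
integrable on $\R_-\times\R_+$.
\end{proof}

\section{The far field of non-radiating solutions}
\label{sec:far}

Let $v$ and $v'$ be non-radiating solutions. In this section, $(w,G)$
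denotes one of the two pairs
\begin{equation}\label{eq:pairs}
 \big((1,\d_1,\d_2)v,\ (1,\d_1,\d_2)F(v)\big),\qquad
 \big(v'-v,\ F(v')-F(v)\big).
\end{equation}
In both cases $w$ is odd in $y$, and \eqref{eq:nonrad} holds weakly in
$L^2$ with $w$ and $G$ in place of $v$ and $F(v)$. Set $c=1/50$, and
\[
 \|\phi\|_Y=\|e^{-c|x'|}\phi\|_{L^{7/2}(\R^2)},\qquad
 [G]_\beta=\sup_t\int_\R e^{\beta|y|}
 \|e^{c|x'|}G(t,\cdot,y)\|_{L^{7/5}(\R^2)}\,dy .
\]
If $\phi$ is odd in $x_j$, Hardy's inequality gives
$\|\phi/x_j\|_Y\lesssim\|\d_j\phi\|_Y+\|\phi\|_Y$. Using \eqref{eq:F},
H\"older's inequality, and \eqref{eq:V} with $r=14/3$ and $r=7/3$
respectively, we obtain
\begin{equation}\label{eq:gain}
 [G]_c<\infty,\qquad
 [G]_{\lambda+c}\lesssim\sup_{t,y}e^{\lambda|y|}\|w(t,\cdot,y)\|_Y
 \quad\text{uniformly in }\lambda\ge0 .
\end{equation}
The \emph{decay rate} $\kappa=\kappa(w)$ is the supremum of the real
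$\lambda$ for which the last supremum is finite.

\subsection{A decomposition}
For $\lambda\ge0$ and $t\ne0$, let
\[
 g_\lambda(t,y)=\frac{-i\,\operatorname{sgn}t}{2\pi}\int_{t\rho<0}
 e^{-it(\rho+i\lambda)^2+i(\rho+i\lambda)y}\,d\rho .
\]
Differentiation and van der Corput's lemma give
\[
 \d_\lambda g_\lambda=\frac1{2\pi}e^{i\lambda^2t-\lambda y},\qquad
 |g_\lambda(t,y)|\lesssim e^{-\lambda y}
 \min\big(|t|^{-1/2},(\lambda|t|)^{-1}\big).
\]
Define
\[
 T_\lambda G(t,\cdot,y)=\iint g_\lambda(t-s,y-\tilde y)\,
 e^{i(t-s)\Delta_{x'}}G(s,\cdot,\tilde y)\,d\tilde y\,ds .
\]
The operator $e^{it\Delta_{x'}}$ maps $L^{7/5}$ to $L^{7/2}$ with norm
$O(|t|^{-3/7})$. Therefore, for $\lambda>0$,
\begin{equation}\label{eq:T}
 \|T_\lambda G(t,\cdot,y)\|_{L^{7/2}}\lesssim
 \lambda^{-1/7}e^{-\lambda y}[G]_\lambda .
\end{equation}
The operator $T_0$ applies the first formula in \eqref{eq:nonrad} to the
negative frequencies in $y$, and the second one to the positive
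frequencies. Hence $T_0G=w$.

Suppose that $[G]_\beta<\infty$. The transform
\[
 \G(s,\eta,\gamma)=\int_{\R^3}G(s,x)e^{-i\eta\cdot x'+\gamma y}\,dx
\]
is holomorphic for $|\IM\eta|<c$, $|\RE\gamma|<\beta$, and it is locally
bounded there, uniformly in $s$. Let $0<\beta_1<\beta_2<\beta$, and let
$\chi$ be smooth and non-increasing, with $\chi=1$ up to $\beta_1$ and
$\chi=0$ beyond $\beta_2$. We write
\[
 \zeta=(\eta,\gamma),\qquad q(\zeta)=\gamma^2-\eta\cdot\eta,\qquad
 p=(\nu,\zeta)\in\R^4 ,
\]
and we define a distribution on $\R^4$ by
\begin{equation}\label{eq:mu}
 \langle\mu,\varphi\rangle=-\frac1{(2\pi)^3}\int_\R ds\int_{\gamma>0}
 \chi(\gamma)\varphi(q(\zeta),\zeta)e^{-isq(\zeta)}\G(s,\zeta)\,d\zeta .
\end{equation}
The inner integral is $O((1+|s|)^{-3/2})$ by the standard bounds for
Fresnel integrals, so this makes sense. Note that
$(\nu-q(\zeta))\mu=0$.

We shall use two expressions for the density of $\mu$. Where $\eta\ne0$,
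take coordinates $(\nu,\gamma,\omega)$, with
$\eta=\sqrt{\gamma^2-\nu}\,\omega$ and $\omega\in\mathbb S^1$. Tested in
$\nu$ against $\psi\in C_0^\infty(\R)$, the density is a constant
multiple of $1_{\gamma>0}\chi(\gamma)I_\psi(\gamma,\omega)$, where
\begin{equation}\label{eq:I}
 I_\psi(\gamma,\omega)=\int_\R ds\int\psi(\nu)e^{-i\nu s}
 \G\big(s,\sqrt{\gamma^2-\nu}\,\omega,\gamma\big)\,d\nu .
\end{equation}
This function is holomorphic in $\gamma$ near the interval
$\{\gamma\in[0,\beta[\ ;\ \gamma^2>\max\supp\psi\}$.

Where $\nu>0$, take coordinates $(\nu,\eta)$. The density is then a
constant multiple of $\chi(\gamma)$ times the Fourier transform in $s$ of
$\G(s,\eta,\gamma)/\gamma$, with $\gamma=\sqrt{\nu+\eta\cdot\eta}$. Apart
from the factor $\chi$, it is a holomorphic function of $\eta$ with
values in the distributions of order two in $\nu$. We say that $\mu$ has
an \emph{analytic density} in the region $\nu>0$, $\gamma<\beta_1$.

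\begin{lem}\label{lem:dec}
The support of $\mu$ is a compact subset of $\{\nu\ge0\}$. The far field
\begin{equation}\label{eq:Phi}
 \Phi(t,x)=\langle\mu,e^{i\nu t+i\eta\cdot x'-\gamma y}\rangle
\end{equation}
satisfies, for $y\ge0$ and uniformly in $t$,
\begin{equation}\label{eq:dec}
 \|w-\Phi\|_Y\lesssim\beta_1^{-1/7}e^{-\beta_1y}[G]_{\beta_2},\qquad
 |\Phi(t,x)|\le C(1+|x|)^Ne^{-y\inf_{\supp\mu}\gamma}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:nonrad}, $\int_\R e^{-is\Delta}G(s)\,ds=0$ weakly. If
$\supp\psi\subset\,]-\infty,0[$, this says that $I_\psi(\gamma,\omega)=0$
for small imaginary $\gamma$. So $I_\psi\equiv0$, and $\nu\ge0$ on
$\supp\mu$. It follows that $|\eta|\le\gamma\le\beta_2$ on $\supp\mu$.

Integrating the formula for $\d_\lambda g_\lambda$ against $\chi$, we
find
\[
 w=T_0G=\Phi-\int\chi'(\lambda)T_\lambda G\,d\lambda .
\]
To justify this, restrict the time integrals to a bounded interval, test
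against $\phi_1(x')\phi_2(y)$ with $\hat\phi_1,\phi_2\in C_0^\infty$, and
let the interval increase to $\R$. The first bound now follows from
\eqref{eq:T}. The distribution $e^{i\nu t}\mu$ is associated with
$G(t+\cdot)$, so it is bounded uniformly in $t$. The second bound follows
from (PW).
\end{proof}

\subsection{The lowest frequency}
For $\kappa\ge0$, let
\[
 \Q_\kappa=\{p\in\R^4\ ;\ \nu=q(\zeta)\ge\kappa^2,\ \gamma\ge0\}.
\]
On this set $\gamma\ge\kappa$, with equality only at the vertex
$(\kappa^2,0,\kappa)$.

\begin{prop}\label{prop:far}
If $w\ne0$, then $0\le\kappa<\infty$. For $0<\eps<c/3$, we may take
$\beta_1=\kappa+\eps$ and $\beta_2=\kappa+2\eps$, and the following holds.

\noindent{\rm1.} We have
$(\kappa^2,0,\kappa)\in\supp\mu\subset\Q_\kappa$.

\noindent{\rm2.} If $\supp\psi\subset\,]-\infty,\kappa^2[$, then
$I_\psi(\gamma,\omega)=0$ for $\gamma$ near $\kappa$.

\noindent{\rm3.} Let $\si>0$. If $\mu$ vanishes near one point of
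$\Q_0\cap\{\nu=\si,\ \gamma<\kappa+\eps\}$, then it vanishes near
$\{\nu=\si\}$.
\end{prop}

\begin{proof}
Since $[G]_c<\infty$, Lemma~\ref{lem:dec} gives $\kappa\ge0$. By
\eqref{eq:gain}, $[G]_\beta<\infty$ for all $\beta<\kappa+c$.

For any admissible $\chi$, \eqref{eq:dec} shows that
$\|\Phi\|_Y=O(e^{-\lambda y})$ as $y\to+\infty$, for all
$\lambda<\min(\kappa,\beta_1)$. Test $\Phi$ against a function of
$(t,x')$ and apply (L). We find that
$\gamma\ge\min(\kappa,\beta_1)$ on $\supp\mu$.

Suppose $\kappa=\infty$. Then $\mu=0$ for every $\chi$. Taking
$\beta_1=\lambda$ and $\beta_2=\lambda+c$, we infer from \eqref{eq:dec}
and \eqref{eq:gain} that
\[
 \sup_{t,y}e^{\lambda|y|}\|w\|_Y\lesssim
 \lambda^{-1/7}\sup_{t,y}e^{\lambda|y|}\|w\|_Y<\infty .
\]
For large $\lambda$ this gives $w=0$. So $\kappa$ is finite.

For $\kappa=0$, the second point was proved in Lemma~\ref{lem:dec}. For
$\kappa>0$, we have $\mu=0$ on $\{\gamma<\kappa\}$. Hence $I_\psi$
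vanishes for $\gamma$ slightly less than $\kappa$, and so identically.
This proves the second point, and the inclusion
$\supp\mu\subset\Q_\kappa$. If the vertex were not in $\supp\mu$, then
\eqref{eq:dec} would give $w$ a decay rate larger than $\kappa$. The
third point follows from the analyticity of the density in $\eta$.
\end{proof}

For the first pair in \eqref{eq:pairs}, the three components of $\mu$ are
its first component multiplied by $1$, $i\eta_1$ and $i\eta_2$. From now
on, $\mu$ and $\Phi$ denote the first components only. The bounds
\eqref{eq:dec} thus hold for $v-\Phi$ and $\Phi$, and also for their
first derivatives in $x'$. In both cases of \eqref{eq:pairs}, $\Phi$ is
odd in $x_1$ and in $x_2$.

\section{Radiation along an edge}
\label{sec:edge}

Near the edge $\{x'=0,\ y>0\}$, we have $S^{-2}\approx4e^{-2y}W(x')$,
where
\[
 W(x')=(\sinh x_1\sinh x_2)^{-2}.
\]
The next result says that the leading part of the source along the edge
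has no frequency below $\kappa^2$.

\begin{prop}\label{prop:edge}
Let $G$ be $F(v)$ or $F(v')-F(v)$, and let $\kappa<\infty$ be the decay
rate of the corresponding pair. Suppose that for $y\ge1$,
\[
 G=e^{-2y}W(x')\Pi+E,\qquad
 \Pi=\langle n,e^{i\nu t+i\eta\cdot x'-\gamma y}\rangle,
\]
where $n\in\mathcal E'(\R^4)$ is supported in
$\{|\eta|\le1,\ \gamma\ge\gamma_0\}$, with $\gamma_0\ge\kappa$. Suppose
that $\Pi$ is odd in $x_1$ and in $x_2$, and is divisible by
$x_1^3x_2^3$. Suppose finally that, for some $\eps_0>0$,
\begin{equation}\label{eq:E}
 \sup_t\int_{y\ge1}|x_1x_2|\,e^{|x'|/2+(\gamma_0+2+\eps_0)y}\,
 |E(t,x)|\,dx<\infty .
\end{equation}
Then $n=0$ in $\{\nu<\kappa^2,\ \gamma<\gamma_0+\eps_0\}$.
\end{prop}

\begin{proof}
\emph{First step: a condition for each transverse direction.} For
$|\IM k|<2$,
\[
 \int_{\R+i\pi/2}\frac{e^{-ikx}}{\sinh^2x}\,dx
 =-\frac{2\pi k}{1-e^{-\pi k}}\,.
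\]
The function $W\Pi$ has no pole in $\{|\IM x_1|,|\IM x_2|<\pi\}$. Shifting
both contours, we obtain, for $\xi$ near $\R^2$,
\[
 \int W\Pi\,e^{-i\xi\cdot x'}dx'=
 \langle n,e^{i\nu t-\gamma y}\widehat W(\xi-\eta)\rangle,\qquad
 \widehat W(k):=\prod_{j=1}^2\frac{2\pi k_j}{1-e^{-\pi k_j}}\,.
\]
Fix $\omega\in\mathbb S^1$, and $\psi$ supported in $]-\infty,\kappa^2[$.
Split $I_\psi(z,\omega)$, defined in \eqref{eq:I}, according to the
decomposition of $G$. In the contribution of $E$, oddness allows us to
replace $e^{-i\xi\cdot x'}$ by $-\sin(\xi_1x_1)\sin(\xi_2x_2)$. By
\eqref{eq:E} and \eqref{eq:gain}, the contributions of $E$ and of the
region $y<1$ are then holomorphic in $z$ near the interval
$J=[\kappa,\gamma_0+2+\eps_0[$. The contribution of the main term is
\begin{equation}\label{eq:main}
 2\pi\Big\langle n,\ \psi(\nu)\,
 \widehat W\big(\sqrt{z^2-\nu}\,\omega-\eta\big)\,
 \frac{e^{z-2-\gamma}}{\gamma+2-z}\Big\rangle ,
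\end{equation}
which is holomorphic near $J$ away from $[\gamma_0+2,\infty[$. By
Proposition~\ref{prop:far}, the sum of all the contributions vanishes near
$z=\kappa$. Hence \eqref{eq:main} extends holomorphically to a
neighborhood of $J$.

Replacing $z$ by $\gamma+2$ in \eqref{eq:main}, except in the
denominator, changes it by a function holomorphic near $J$. The result is
the Cauchy transform of a distribution in $\gamma$. Its jump across $J$ is
zero, so this distribution vanishes for $\gamma<\gamma_0+\eps_0$. With
$R=\sqrt{(\gamma+2)^2-\nu}$, we have shown that
\begin{equation}\label{eq:circle}
 \int\widehat W(R\omega-\eta)\,n(\nu,\eta,\gamma)\,d\eta=0
 \quad\text{in }\mathcal O=\{\nu<\kappa^2,\ \gamma<\gamma_0+\eps_0\},
\end{equation}
as a distribution in $(\nu,\gamma)$. Note that $R\ge2$ on the part of
$\supp n$ lying over $\mathcal O$.

\smallbreak
\emph{Second step: these conditions are complete.} Write
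$\omega=(\cos\vartheta,\sin\vartheta)$ and $\xi=R\omega$. Fix $\alpha$
with $\cos\alpha>3/5$, $\sin\alpha>3/5$, and $\tan\alpha$ irrational. For
$\vartheta=\alpha+ib$,
\[
 \RE\xi=R\cosh b\,(\cos\alpha,\sin\alpha).
\]
So $\RE(\xi_j-\eta_j)>0$ when $\RE\vartheta$ is near $\alpha$, and
\eqref{eq:circle} extends analytically to all such $\vartheta$. Expanding
$\widehat W$ in a geometric series, we obtain
\[
 \sum_{m\in\N^2}e^{-\pi m\cdot\xi}D_m(\vartheta)=0,\qquad
 D_m(\vartheta)=\int(\xi_1-\eta_1)(\xi_2-\eta_2)e^{\pi m\cdot\eta}
 \,n\,d\eta ,
\]
where $0\in\N$. Each $D_m$ is a trigonometric polynomial in $\vartheta$,
whose coefficients are distributions on $\mathcal O$.

The numbers $m_1\cos\alpha+m_2\sin\alpha$ are distinct and tend to
infinity. Order the indices by these numbers, and suppose that $m$ is the
first one for which $D_m\not\equiv0$. Multiply the identity by
$e^{\pi m\cdot\xi}$, and apply it to a test function on $\mathcal O$.
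Derivatives in $(\nu,\gamma)$ cost only powers of $e^b$ and of the
summation index. Hence $D_m(\alpha+ib)=O(e^{-c'\cosh b})$ as
$b\to+\infty$, for some $c'>0$. A trigonometric polynomial with this
decay is zero, a contradiction.

Thus all the $D_m$ vanish. The coefficient of $\sin2\vartheta$ gives
$\int e^{\pi m\cdot\eta}\,n\,d\eta=0$ in $\mathcal O$, for all
$m\in\N^2$. Polynomials in $e^{\pi\eta_1}$ and $e^{\pi\eta_2}$ are dense
in $C^\infty(\R^2)$, and the proposition follows.
\end{proof}

\begin{rema}
The second step is where three factors are needed. With two factors,
$\omega$ would only take the values $\pm1$.
\end{rema}

\section{A local theorem of supports}
\label{sec:titch}

For a distribution $\mu'$ on $\R^4$, let $\check\mu'$ be its image under
$\nu\mapsto-\nu$. The point $p_c$ below lies on a concave part of the
boundary of $\Q_\kappa+\Q_\kappa+\check\Q_\kappa$, so (TL) gives no
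information there. This section is independent of the previous ones.

\begin{prop}\label{prop:titch}
Let $\kappa\ge0$ and $\si_1>\kappa^2$. Set
\[
 p_0=(\kappa^2,0,\kappa),\quad p_1=(\si_1,0,\sqrt{\si_1}),\quad
 p_c=(2\kappa^2-\si_1,0,2\kappa+\sqrt{\si_1}).
\]
Let $\mu,\mu'\in\mathcal E'(\R^4)$ be supported in $\Q_\kappa$ and
annihilated by $\nu-q(\zeta)$, with $p_0\in\supp\mu$. Suppose that near
$p_1$, in the coordinates $(\nu,\eta)$, $\mu'$ has the density
\[
 \sum_{\alpha\in\N^2}a_\alpha(\nu)\eta^\alpha,\qquad
 |\langle a_\alpha,\psi\rangle|\le C\varrho_1^{-|\alpha|}\|\psi\|_{C^2}.
\]
If $n=\mu*\mu*\check\mu'$ vanishes near $p_c$, then $a_0=0$ near $\si_1$.
\end{prop}

The idea is to find a complex ray along which the Laplace transform of
$\mu$ is close to an exponential. Tested along that ray, $\mu$ acts almost
like a Dirac mass.

\begin{proof}
Set
\[
 b_0=\frac1{2\sqrt{\si_1}},\qquad\Lambda=\si_1^{-3/2},\qquad
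 P_0=(b_0,0,1)\in\R\times\R^2\times\R .
\]

\emph{First step: localization.} Suppose that $p_c$ is the sum of two
points of $\Q_\kappa$ and of a reflected point of $\Q_\kappa$. The latter
comes from a point with $\nu\ge\si_1$. Comparing the coordinates $\gamma$,
we see that the three points are $p_0,p_0,p_1$. So the hypotheses are
preserved if we cut off $\mu$ to $|p-p_0|\le\varrho$, and multiply $\mu'$
by $\chi_1(\eta)\chi_2(\nu)$. Here $\chi_1$ and $\chi_2$ equal $1$ near
$0$ and $\si_1$ respectively, and are supported within distance $\varrho$
of these points. We absorb $\chi_2$ into the $a_\alpha$. The number
$\varrho$ will be small in terms of $\kappa$, $\si_1$ and $\varrho_1$
only.

Consider the function
\[
 \Theta(p)=(p-p_c)\cdot P_0+\Lambda(\nu-2\kappa^2+\si_1)^2 .
\]
Let $p\in\supp n$ come from three points $(\nu_j,\eta_j,\gamma_j)$. Set
$d=\nu_1+\nu_2-2\kappa^2\ge0$ and $e=\nu_3-\si_1$. Then
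\[
 \Theta(p)=\Lambda(d-e)^2+b_0d-b_0(\sqrt{\nu_3}-\sqrt{\si_1})^2
 +(\gamma_1+\gamma_2-2\kappa)+(\gamma_3-\sqrt{\nu_3}).
\]
For small $\varrho$, the subtracted term is at most
\[
 \frac\Lambda4e^2\le\frac\Lambda2(d-e)^2+\frac{b_0}2d .
\]
So $\Theta(p)\ge0$, with equality only if $p=p_c$. Since
$p_c\notin\supp n$,
\begin{equation}\label{eq:Theta}
 \min_{\supp n}\Theta>0 .
\end{equation}

\smallbreak
\emph{Second step: choice of a point.} Let
$\mathcal L(P)=\langle\mu,e^{-(p-p_0)\cdot P}\rangle$ for $P\in\C^4$. On
$\supp\mu$,
\[
 (p-p_0)\cdot P_0\ge\frac{b_0}\varrho(\nu-\kappa^2)^2
 +\frac{|\eta|^2+(\gamma-\kappa)^2}{2\kappa+2}\,.
\]
For $w=(w_0,w')\in\C\times\C^3$, set $B(w)=\delta|w_0|^2+K|w'|^2$, with
$\delta=\varrho/(2b_0)$ and $K=\kappa+1$. By (PW), for $\tau\ge1$,
\begin{equation}\label{eq:Lbound}
 |\mathcal L(\tau P_0+w)|\lesssim(\tau+|w|)^Ne^{B(w)/2\tau}.
\end{equation}
Hence $|\mathcal L(\tau P_0+w)|e^{-B(w)/\tau}$ attains its maximum at some
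point $w_\tau$.

This maximum is $e^{o(\tau)}$ along a sequence $\tau\to+\infty$. Indeed,
otherwise it would be $O(e^{-a\tau})$ for some $a>0$. By Cauchy's
estimates, so would every derivative of $\mathcal L$ at $\tau P_0$. Apply
(L) to the image of $\varphi\mu$ under $p\mapsto(p-p_0)\cdot P_0$, for
every polynomial $\varphi$. By density of polynomials, $\mu$ would vanish
near $p_0$, which is excluded.

From now on, $\tau$ runs through such a sequence. Set
$P_\tau=\tau P_0+w_\tau$. By \eqref{eq:Lbound}, $w_\tau=o(\tau)$ and
$|\mathcal L(P_\tau)|=e^{o(\tau)}$. Define
\[
 p_\tau=(\nu_\tau,\zeta_\tau)=p_0-\frac2\tau
 \big(\delta\,\overline{w_{\tau,0}},K\,\overline{w_\tau'}\big),\qquad
 \mu_\tau=\frac{e^{-(p-p_0)\cdot P_\tau}}{\mathcal L(P_\tau)}\,\mu ,
\]
so that $p_\tau\to p_0$, and
\[
 H_\tau(w)=\langle\mu_\tau,e^{-\sqrt\tau(p-p_\tau)\cdot w}\rangle .
\]
The maximality of $w_\tau$ means exactly that
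\begin{equation}\label{eq:H}
 H_\tau(0)=1,\qquad|H_\tau(w)|\le e^{B(w)}\quad\text{on }\C^4 .
\end{equation}
After extracting a subsequence, $H_\tau\to H$ locally uniformly.

\smallbreak
\emph{Third step: the test functions.} For $\ell\in\C$, define
$(b,z,y)\in\C\times\C^2\times\C$ and $r$ by
\[
 \tau(b,z,y)=P_\tau+\tau\ell\big(1,-\nabla q(\zeta_\tau)\big),\qquad
 r=\sqrt{y^2-z\cdot z}\,.
\]
As $\tau\to\infty$, we have $(b,z,y)\to(b_0+\ell,0,1-2\kappa\ell)$. Let
$D$ be a small complex disc centered at $\si_1$, depending only on
$\kappa$ and $\si_1$. By the implicit function theorem, for $\si\in D$ and
$\tau$ large, the equation
\[
 2\sqrt\si\,b=r
\]
has a holomorphic solution $\ell=\ell_\tau(\si)$, which converges
uniformly to
\[
 \ell_\infty(\si)=\frac{1-\sqrt{\si/\si_1}}{2(\kappa+\sqrt\si)}\,.
\]
We take $\ell=\ell_\tau(\si)$ from now on, and we choose $D$ so small that
$K|\ell|\le1/8$. Set
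\begin{gather*}
 c_\tau(\si)=\mathcal L(P_\tau)^2\,e^{-2p_0\cdot P_\tau+2\tau\ell
 q(\zeta_\tau)},\\
 \varphi_{\tau,\si}(p)=\frac{\tau\,e^{\tau r\sqrt\si/2}}{c_\tau(\si)}
 \exp\Big(-\tau\,p\cdot(b,z,y)-\Lambda\tau(\nu-2\nu_\tau+\si)^2\Big).
\end{gather*}
Locally uniformly in $p$, we have
\[
 \tau^{-1}\log|\varphi_{\tau,\si}(p)|=-\Theta(p)+O(|\si-\si_1|)+o(1).
\]
By \eqref{eq:Theta}, there are $c'>0$ and a real interval $I$ centered at
$\si_1$ such that
\begin{equation}\label{eq:small}
 \langle n,\varphi_{\tau,\si}\rangle=O(e^{-c'\tau})
 \quad\text{uniformly for }\si\in I .
\end{equation}

\smallbreak
\emph{Fourth step: the two factors $\mu$.} We now compute the same pairing
factor by factor. When $\nu=q(\zeta)$,
\[
 p\cdot\big(1,-\nabla q(\zeta_\tau)\big)=q(\zeta-\zeta_\tau)-q(\zeta_\tau).
\]
Denote by $(\nu,\eta,\gamma)$ the variable of $\mu'$, and set
$s=\sqrt\tau(\nu-\si)$. After division by $c_\tau(\si)$, the two factors
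$\mu$ contribute
\[
 \Big\langle\mu_\tau\otimes\mu_\tau,\
 e^{-\tau\ell q(\zeta_1-\zeta_\tau)-\tau\ell q(\zeta_2-\zeta_\tau)
 -\Lambda(\sqrt\tau(\nu_1+\nu_2-2\nu_\tau)-s)^2}\Big\rangle
 =:e^{-\Lambda s^2}J_\tau(\ell,s).
\]
The function $J_\tau$ is entire. Let $g_0,\dots,g_6$ be independent
standard Gaussian variables, and set
\[
 Z=(g_1,g_2,ig_3),\qquad Z'=(g_4,g_5,ig_6),\qquad
 \beta=-2\Lambda s+i\sqrt{2\Lambda}\,g_0 .
\]
The identity $\E e^{ag_0}=e^{a^2/2}$ gives
\begin{equation}\label{eq:J}
 J_\tau(\ell,s)=\E\big[H_\tau(\beta,\sqrt{2\ell}\,Z)\,
 H_\tau(\beta,\sqrt{2\ell}\,Z')\big].
\end{equation}
We may assume that $\delta\Lambda\le1/32$. Then \eqref{eq:H} yields
$|J_\tau(\ell,s)|\lesssim e^{\Lambda s^2/4}$ for real $s$. Moreover,
$J_\tau$ converges to the function $J$ defined by \eqref{eq:J} with $H$ in
place of $H_\tau$.

\smallbreak
\emph{Fifth step: the factor $\mu'$.} This factor is tested against
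$e^{\tau(\nu b-\eta\cdot z-\gamma y)}$. For $(\nu,\si)\in D^2$, set
\[
 M_{\alpha,\tau}(\nu,\si)=\tau\int\eta^\alpha\chi_1(\eta)\,
 e^{-\tau(\eta\cdot z+y\sqrt{\nu+\eta\cdot\eta}-r\sqrt\nu)}\,d\eta .
\]
The phase vanishes at its critical point $\eta_c=-\sqrt\nu\,z/r$, which
tends to $0$ as $\tau\to\infty$. Deform the contour to
$\eta+\chi_0(\eta)\eta_c$, where $\chi_0=1$ near $0$ and $\chi_1=1$ near
$\supp\chi_0$. For $D$ and $\varrho$ small and $\tau$ large, the real part
of the phase on the new contour is $\gtrsim|\eta|^2$. Laplace's method
gives
\[
 |M_{\alpha,\tau}|\lesssim(2\varrho)^{|\alpha|},\qquad
 M_{0,\tau}\to\frac{2\pi\sqrt\nu}{1-2\kappa\ell_\infty(\si)},\qquad
 M_{\alpha,\tau}\to0\quad(\alpha\ne0).
\]
Since $2\sqrt\si\,b=r$, the remaining exponent is
\[
 \tau\Big(\nu b-r\sqrt\nu+\frac{r\sqrt\si}2\Big)
 =\frac{r\,s^2}{2\sqrt\si(\sqrt\nu+\sqrt\si)^2}
 =:\big(\Lambda-\Lambda_\tau(\nu,\si)\big)s^2 .
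\]
The function $\Lambda_\tau$ has a limit $\Lambda_\infty$, with
$\Lambda_\infty(\si_1,\si_1)=7\Lambda/8$. We may thus assume that
$\RE\Lambda_\tau\ge3\Lambda/4$ on $D^2$. Altogether,
\[
 \langle n,\varphi_{\tau,\si}\rangle=\sum_\alpha\big\langle a_\alpha(\nu),
 \Psi_{\alpha,\tau}\big(\nu,\si,\sqrt\tau(\nu-\si)\big)\big\rangle,
\]
where
\[
 \Psi_{\alpha,\tau}(\nu,\si,s)=M_{\alpha,\tau}(\nu,\si)\,
 e^{-\Lambda_\tau(\nu,\si)s^2}J_\tau(\ell_\tau(\si),s).
\]
For real $s$, this function is holomorphic in $(\nu,\si)\in D^2$, and it
is bounded by $C(2\varrho)^{|\alpha|}e^{-\Lambda s^2/2}$.

\smallbreak
\emph{Last step: passage to the limit.} Let $\phi\in C_0^\infty(I)$.
Multiply \eqref{eq:small} by $\sqrt\tau\,\phi(\si)$, integrate in $\si$,
and take $s$ as the variable of integration:
\[
 \sum_\alpha\Big\langle a_\alpha(\nu),\int\phi\Big(\nu-\frac s{\sqrt\tau}
 \Big)\Psi_{\alpha,\tau}\Big(\nu,\nu-\frac s{\sqrt\tau},s\Big)ds
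 \Big\rangle\longrightarrow0 .
\]
By Cauchy's estimates, the integrals are $O((2\varrho)^{|\alpha|})$ in
$C^3$ near $\supp\chi_2$. They converge pointwise, hence in $C^2$. Since
$2\varrho<\varrho_1$, we can pass to the limit. We obtain
$\langle a_0,\phi\,m\rangle=0$, where $m$ is the holomorphic function
\[
 m(\nu)=\frac{2\pi\sqrt\nu}{1-2\kappa\ell_\infty(\nu)}
 \int e^{-\Lambda_\infty(\nu,\nu)s^2}J(\ell_\infty(\nu),s)\,ds .
\]
Now $\ell_\infty(\si_1)=0$, and $J(0,s)=\E[H(\beta,0)^2]$. By
\eqref{eq:H} and Schwarz's lemma on the disc of radius
$\delta^{-1/2}+|\beta|$,
\[
 |H(\beta,0)^2-1|\le C\sqrt\delta\,|\beta|\,e^{4\delta|\beta|^2},
\]
with an absolute constant $C$. Therefore
\[
 m(\si_1)=2\pi\sqrt{\si_1}\Big(\int e^{-7\Lambda s^2/8}ds+O(\sqrt\delta)
 \Big),
\]
where the constant in the error term depends only on $\Lambda$. This is
nonzero if $\varrho$ was chosen small enough. Hence $a_0=0$ near $\si_1$.
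\end{proof}

\section{Rigidity and asymptotic completeness}
\label{sec:proof}

We first record the estimate used to check \eqref{eq:E}. Let
$\|\phi\|_{Y_1}=\|\phi\|_Y+\|\nabla_{x'}\phi\|_Y$, and let
$\theta\in\{0,1/10\}$. If $\phi_1$ and $\phi_2$ are odd in $x_1$ and in
$x_2$, then
\begin{multline}\label{eq:tri}
 \int|x_1x_2|\,e^{|x'|/2}\,W^{1+\theta/2}\,
 |\phi_1||\phi_2||\phi_3||\phi_4|^\theta\,dx'\\
 \lesssim\|\phi_1\|_{Y_1}\|\phi_2\|_{Y_1}\|\phi_3\|_Y\|\phi_4\|_Y^\theta .
\end{multline}
Indeed, the integrand is at most
\[
 Ce^{-|x'|}|x_1x_2|^{-\theta}\,|\phi_1/x_1|\,|\phi_2/x_2|\,|\phi_3|\,
 |\phi_4|^\theta .
\]
We apply the inequalities of Hardy and H\"older, noting that
$1-2(3+\theta)/7>\theta$.

Let $v\ne0$ be a non-radiating solution, and let $\kappa_0$ be the decay
rate of $(1,\d_1,\d_2)v$. Take $\mu$ and $\Phi$ from
Proposition~\ref{prop:far}, with $\eps$ so small that $|\eta|\le1/3$ on
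$\supp\mu$. Since $\mu$ is invariant under $\eta\mapsto-\eta$, the
function $\overline\Phi$ is represented as in \eqref{eq:Phi} by the
distribution $\mu^\dagger$, the image of $\overline\mu$ under
$\nu\mapsto-\nu$.

\subsection{The lowest frequency is isolated}
For $y\ge1$, write
\[
 F(v)=4f'(0)e^{-2y}W\,\Phi^2\overline\Phi+E .
\]
The error $E$ has three sources.
\begin{itemize}
\item We replaced $\mathcal N$ by its cubic part. By \eqref{eq:DN}, this
error is $O(|v/S|^{2+1/10}|v|)$, and it gains a factor $e^{-y/10}$.
\item We replaced $\sinh^{-2}y$ by $4e^{-2y}$. This error gains a factor
$e^{-2y}$.
\item We replaced $v$ by $\Phi$. By \eqref{eq:dec}, this error gains a
factor $e^{-\eps y}$.
\end{itemize}
The $Y_1$ norms of $v$ and $\Phi$ are $O(e^{-\lambda y})$ for all
$\lambda<\kappa_0$. So \eqref{eq:tri} gives \eqref{eq:E}, with
$\gamma_0=3\kappa_0$ and $\eps_0=\eps/2$. Since $f'(0)\ne0$,
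Proposition~\ref{prop:edge} yields
\begin{equation}\label{eq:cubic}
 \mu*\mu*\mu^\dagger=0\quad\text{in }
 \{\nu<\kappa_0^2,\ \gamma<3\kappa_0+\eps/2\}.
\end{equation}

Let $\kappa_0<\sqrt{\si_1}<\kappa_0+\eps/2$. Let ${\bf e}$ be a point of
the hyperboloid $\{q=1\}$ close to $(0,0,1)$, and let $L$ be a Lorentz
transformation of the variable $\zeta$ which maps ${\bf e}$ to $(0,0,1)$.
It preserves $q$, $\Q_{\kappa_0}$, convolution products, and the
analyticity of the density. By Proposition~\ref{prop:far}, the point
$(\kappa_0^2,\kappa_0{\bf e})$ belongs to $\supp\mu$. By \eqref{eq:cubic},
the triple convolution vanishes near
\[
 \big(2\kappa_0^2-\si_1,\ (2\kappa_0+\sqrt{\si_1}){\bf e}\big).
\]
We may therefore apply Proposition~\ref{prop:titch} to the images of $\mu$
and $\overline\mu$ under $L$. It shows that the density of $\mu$,
restricted to the curve $\zeta=\sqrt\nu\,{\bf e}$, vanishes for $\nu$ near
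$\si_1$.

Letting $\si_1$ and ${\bf e}$ vary, we see that $\mu$ vanishes near
$(\si_1,0,\sqrt{\si_1})$. By the last point of
Proposition~\ref{prop:far}, $\mu=0$ for
$\kappa_0^2<\nu<(\kappa_0+\eps/2)^2$.

We now replace $\eps$ by $\eps/5$ in the definition of $\mu$ and $\Phi$.
Then
\begin{equation}\label{eq:single}
 \supp\mu\subset\{\nu=\kappa_0^2\}.
\end{equation}
Since $\Phi$ is bounded in time, it follows that
$\Phi(t,x)=e^{i\kappa_0^2t}\Phi(0,x)$.

\subsection{Proof of Theorem~\ref{theo:rigid}}
Fix $T\in\R$, and set
\[
 v'=e^{-i\kappa_0^2T}v(\cdot+T),\qquad h=v'-v .
\]
The solution $v'$ is non-radiating, and it has the same far field $\Phi$
as $v$. Suppose that $h\ne0$. By \eqref{eq:dec} and
Proposition~\ref{prop:far}, its decay rate $\kappa_1$ satisfies
\[
 \kappa_0+\eps\le\kappa_1<\infty .
\]
Let $\mu_1$ and $\Phi_1$ be associated with $h$, for a parameter
$\eps_1\le\eps$ so small that $|\eta|\le1/3$ on $\supp\mu_1$. We have
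\[
 F(v')-F(v)=\int_0^1D\mathcal N\Big(\frac{v+ah}S\Big)h\,da .
\]
Hence, for $y\ge1$,
\[
 F(v')-F(v)=4f'(0)e^{-2y}W\big(2|\Phi|^2\Phi_1+\Phi^2\overline{\Phi_1}
 \big)+E .
\]
The error has the same three sources as before. We apply \eqref{eq:tri}
with $h$, $\Phi_1$ or $h-\Phi_1$ in the role of $\phi_3$. This gives
\eqref{eq:E}, with $\gamma_0=2\kappa_0+\kappa_1$ and $\eps_0=\eps_1/2$. By
Proposition~\ref{prop:edge},
\[
 2\,\mu*\mu^\dagger*\mu_1+\mu*\mu*\mu_1^\dagger=0\quad\text{in }
 \{\nu<\kappa_1^2,\ \gamma<2\kappa_0+\kappa_1+\eps_1/2\}.
\]
By \eqref{eq:single}, the first term is supported in
$\{\nu\ge\kappa_1^2\}$. The second one is supported in
$\{\nu\le2\kappa_0^2-\kappa_1^2\}$, and
$2\kappa_0^2-\kappa_1^2<\kappa_1^2$. So the second term vanishes for
$\gamma<2\kappa_0+\kappa_1+\eps_1/2$. But by (TL) and the first point of
Proposition~\ref{prop:far}, the minimum of $\gamma$ on its support equals
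$2\kappa_0+\kappa_1$. This is a contradiction.

Thus $v(t+T)=e^{i\kappa_0^2T}v(t)$ for all $t$ and $T$. That is, $u$ is a
standing wave, with $\omega=\kappa_0^2-3$.\qed

\subsection{Proof of Theorem~\ref{theo:SR} and
Corollary~\ref{cor:bounded}}
By Proposition~\ref{prop:compact}, the continuous curve $r(t)$, $t\ge0$,
is relatively compact in $H^1$. Its set $\mathcal K_0$ of limit points as
$t\to+\infty$ is therefore compact and connected, and it attracts $r(t)$.
By Theorem~\ref{theo:rigid}, $\mathcal K_0/S$ consists of profiles of
standing waves. Since $e^{-it\Delta}v(t)\rightharpoonup v_+$, conservation
of mass gives
\[
 \|r(t)\|_{L^2}^2\to\|v_0\|_{L^2}^2-\|v_+\|_{L^2}^2 .
\]
Theorem~\ref{theo:SR} follows, with $u_+=v_+/S$ and
\[
 \mathcal K=\{e^{i\theta}\phi/S\ ;\ \theta\in\R,\ \phi\in\mathcal K_0\}.
\]
For negative times, consider $\overline u(-t)$.

Finally, let $u$ be as in Corollary~\ref{cor:bounded}, with $|u|\le M$.
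Modify $f$ on $]M^2,\infty[$ so that \eqref{eq:f} holds. Then $u$ solves
the modified equation, and Theorem~\ref{theo:SR} applies. Up to a phase,
each $Q\in\mathcal K$ is a weak limit of $u(t_n)$, so $|Q|\le M$. Hence
$Q$ is a profile for the original equation.\qed

\appendix
\section{On the presence of standing waves}
\label{sec:app}

If $f\ge0$, pair the equation for $Q$ with $Q$. Since $\omega\ge-3$, we
get $\nabla(SQ)=0$, so $Q=0$. Thus all radial solutions scatter.

In the focusing case the standing wave cannot be omitted. Let
$f(s)=-s/(1+s)$ and $\mathcal F(s)=\int_0^sf$. The conserved energy of
\eqref{eq:flat} is
\[
 \mathcal H(v)=\|\nabla v\|_{L^2}^2+\int S^2\mathcal F(|v|^2/S^2)\,dx .
\]
Choose $\phi\in H^1_{\rm odd}$ with $\|\nabla\phi\|_{L^2}<\|\phi\|_{L^2}$.
By dominated convergence,
\[
 A^{-2}\mathcal H(A\phi)\to\|\nabla\phi\|_{L^2}^2-\|\phi\|_{L^2}^2<0
 \quad\text{as }A\to\infty .
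\]
So the open set $\{\mathcal H<0\}$ is not empty.

Suppose that $\mathcal K=\{0\}$. Then $v(t)\rightharpoonup0$ in $H^1$ as
$t\to+\infty$. By Rellich's theorem and \eqref{eq:V} with $r=3/2$, we have
$\int V|v(t)|^2dx\to0$. The potential energy thus tends to zero, and
$\mathcal H(v_0)\ge0$. Consequently, for every $v_0$ of negative energy,
the set $\mathcal K$ in Theorem~\ref{theo:SR} consists of nonzero
profiles.

\end{document}
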